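\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Q{\mathbb Q}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\F{\mathbb F}
\def\A{\mathbb A}\def\O{\mathcal O}\def\X{\mathcal X}\def\K{\mathcal K}
\def\cS{\mathcal S}\def\G{\mathcal G}
\def\p{\mathfrak p}\def\pb{\overline{\mathfrak p}}\def\q{\mathfrak q}
\def\cc{\mathfrak c}\def\m{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Reg}{Reg}\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Eu}{Eu}\DeclareMathOperator{\ev}{ev}
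\DeclareMathOperator{\fib}{fib}\DeclareMathOperator{\diag}{diag}

\title[Eisenstein cocycles and the Gross--Stark formula]
{Eisenstein cocycles over imaginary quadratic fields and the Gross--Stark formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be any finite extension of an imaginary quadratic field in which $p$ splits. We prove the analogue of the Gross--Stark formula for the $p$-adic Hecke $L$-function of $F$. It holds for every character of finite order, for trivial zeros of every order and along every $\Z_p$-extension, and no hypothesis of Leopoldt type is made. The proof uses the Eisenstein cocycle and no modular forms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Trivial zeros of $p$-adic $L$-functions}

Let $\chi$ be a totally odd character of a totally real field, and let $r$ be the number of primes $v\mid p$ with $\chi(v)=1$. Gross \cite{Gr1} predicted that the $p$-adic $L$-function of $\chi$ has a zero of order $r$ at $s=0$, and that its $r$-th Taylor coefficient is $L(\chi,0)$ times an explicit $p$-adic regulator. Charollois and Dasgupta \cite{CD} and Spiess \cite{Sp} deduced from integral versions of the Eisenstein cocycle \cite{Scz} that the order is at least $r$. The formula for the coefficient was established by Dasgupta, Darmon and Pollack \cite{DDP} in rank one, under some hypotheses, and by Dasgupta, Kakde and Ventullo \cite{DKV} in general. Both proofs rest on congruences between Hilbert modular forms.

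Fl\'orez, Karabulut and Wong \cite{FKW} carried Sczech's cocycle over to an extension $F$ of an imaginary quadratic field $K$, in the hope of obtaining results of this kind for the $p$-adic $L$-function of Colmez and Schneps \cite{CS}. The critical values are by now well understood. Their algebraicity, integrality and $p$-adic interpolation are treated by Bergeron, Charollois and Garc\'ia \cite{BCG}, Kings and Sprang \cite{KS,KS2} and Fl\'orez \cite{Fl}, and Kufner \cite{Ku} has deduced Deligne's conjecture for them.

The trivial zeros, however, occur at characters of finite order, which are not critical. For $F=K$ they are simple to describe, since $r\le1$, and the derivative formula is known; see \cite{Bl,BS,CH}. For CM fields, B\"uy\"ukboduk and Sakamoto \cite{BS} obtain a formula from conjectures on Rubin--Stark elements, and Betina and Hsieh \cite{BH} prove a formula for the first derivative under a hypothesis of Leopoldt type. A general extension $F/K$ is not a CM field. It has neither a Shimura variety nor known Stark units, and to our knowledge no formula has been published for it, even when $r=1$. We prove one for all $F$ and all $r$.

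\subsection{Main result}

Fix $K\subset\C$ and an isomorphism $\C\simeq\C_p$. Assume that $p=\p\pb$ splits in $K$, where $\p$ is the prime induced by $K\to\C_p$. We allow $p=2$. Let $F/K$ have degree $n\ge1$, and put $\Sigma_F=\Hom_K(F,\C_p)$ and $N=N_{F/K}$. For a finite set $S$ of primes of $F$ not dividing $\p$, let $G_S$ be the Galois group of the maximal abelian extension of $F$ unramified outside $S$ and $\p$. The Artin map $\rec$ sends uniformizers to arithmetic Frobenius elements.

The $p$-adic $L$-function $L_S$ is a function on $p$-adic characters of $G_S$. Let $\psi$ be a Hecke character unramified outside $S$ and $\p$, with $\psi((a))=N(a)^{-l}$ for $a\equiv1$ modulo the conductor, where $l\ge3$. Then its $p$-adic avatar $\hat\psi$ satisfies
\begin{equation}\label{interp}
L_S(\hat\psi)=C_F\big((l-1)!\,\varpi^{l}\big)^n\prod_{v\mid\p}\gamma(1,\psi_v^{-1})\cdot L^{S\cup\p}(\psi,0).
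\end{equation}
Here $C_F\ne0$, the constant $\varpi$ is the quotient of a $p$-adic by a complex period, $\gamma$ is Tate's local factor, and the superscript lists the omitted Euler factors. This property determines $L_S$. Up to a constant and a translation in $G_S$, it is the function of \cite{CS,KS}. We shall construct it afresh in \S\ref{measure}.

Let $\chi\neq1$ be a character of finite order of $F$, cutting out the field $H$. Let $S$ consist of the primes above $\pb$ and the primes $v\nmid\p$ at which $\chi$ ramifies. Let $R$ be the set of primes above $\pb$ that split completely in $H$, and put $r=|R|$. We write
\[
L_p=L_S,\qquad L_p^*=L_{S\setminus R},
\]
so that $L_p^*$ is the function from which the vanishing Euler factors have been removed.

The $\chi^{-1}$-eigenspace of $\O_H[1/\pb]^\times\otimes\C_p$ has dimension $n+r$. Choose a prime $w(v)$ of $H$ above each $v\in R$, and an extension $\tilde\tau$ to $H$ of each $\tau\in\Sigma_F$. Choose a basis of the eigenspace consisting of units $u_1,\dots,u_n$ and of elements $u_v$ ($v\in R$) with $\mathrm{ord}_{w(v')}(u_v)=\delta_{vv'}$. For a continuous homomorphism $\eta:G_S\to\Q_p$, put $\eta_v=\eta\circ\rec_v$, a function on $F_v^\times=H_{w(v)}^\times$. Define
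\[
\Reg(\chi)=\det\big(\log_p\tilde\tau(u_i)\big),\qquad
\Reg(\chi,\eta)=\det\begin{pmatrix}\log_p\tilde\tau(u_i)&\log_p\tilde\tau(u_{v'})\\-\eta_v(u_i)&-\eta_v(u_{v'})\end{pmatrix}.
\]

\begin{theorem}\label{main}
There is a constant $c(\chi)\in\C_p^\times$ such that $L_p^*(\chi)=c(\chi)\Reg(\chi)$ and, for every $\eta$,
\[
L_p(\chi e^{s\eta})=c(\chi)\Reg(\chi,\eta)\,s^r+O(s^{r+1}).
\]
\end{theorem}

\begin{corollary}\label{cor}
The value $L_p^*(\chi)$ is nonzero if and only if $\Reg(\chi)\neq0$. In that case
\[
\lim_{s\to0}\frac{L_p(\chi e^{s\eta})}{s^r}=\frac{\Reg(\chi,\eta)}{\Reg(\chi)}\,L_p^*(\chi),
\]
and the order of vanishing is exactly $r$ along all $\Z_p$-extensions of $K$, with at most $r$ exceptions.
\end{corollary}

\begin{remark}
The trivial character is covered by Proposition \ref{leading}. We do not prove that the regulators are nonzero, which is an open problem in transcendence, and we do not evaluate $c(\chi)$, which would amount to a $p$-adic Stark conjecture. CM types that are not induced from an imaginary quadratic field are not treated.
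\end{remark}

The proof differs from the one for totally real fields. We compute the singularity of the Eisenstein cocycle at the origin, and this gives the leading term for the trivial character of any field. Applied to $H$, it shows that the product of the leading terms over all characters of $\Gal(H/F)$ is proportional to the product of the regulators. Both are polynomials in $\eta$. We enlarge the space of $\eta$ by allowing tame ramification, until unique factorization matches the two products term by term. This is Lemma \ref{key}, the technical core of the paper.

Several ingredients come from elsewhere. The use of equivariant coherent cohomology of a CM abelian scheme is due to Kings and Sprang \cite{KS}. The homological treatment of trivial zeros is that of Spiess \cite{Sp} and Dasgupta and Spiess \cite{DS}. The formula for the trivial character is an analogue of Colmez's residue formula \cite{Co} and of Gross's refined class number formula \cite{Gr2}, which Hirose \cite{Hi} has studied by Shintani's method. Separating characters through the irreducibility of regulator polynomials is an idea used by Tan \cite{Ta} over function fields. The language of \S\ref{aux} follows Sweeting \cite{Sw}.

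Section \ref{sec2} constructs the cocycle. In Section \ref{sec3} we evaluate it on cycles and deduce Theorem \ref{main} from Lemma \ref{key}, whose proof occupies Section \ref{sec4}.

\section{The Eisenstein cocycle $\Psi$}\label{sec2}

Groups are regarded as discrete unless we say otherwise, and $\cS(X)$ denotes the locally constant, compactly supported functions $X\to\Z$.

\subsection{The local cocycle}

Let $W$ be the ring of integers in a finite extension of the completed maximal unramified extension of $\Q_p$, to be enlarged when needed. Put $W_m=W/p^m$. Let $E/W$ be an elliptic curve with $\O_K$-action and $E(\C)=\C/\O_K$, and put $A=\O_F\otimes_{\O_K}E$. Then $A(\C)=\C^{\Sigma_F}/\O_F$, with coordinates $w_\tau$.

The formal group of $E$ is $E[\p^\infty]$, and we identify it with $\widehat{\mathbb G}_m$. Write $\O_\p=\O_F\otimes_{\O_K}\O_{K,\p}$ and $F_\p=\O_\p[1/p]$. The character group of $\widehat A$ is the inverse different $V\subset F_\p$. Thus the functions on $\widehat A$ are the $W$-valued measures on $V$. In logarithmic coordinates $z_\tau$, the character $t\in V$ is $\exp(\sum\tau(t)z_\tau)$. Its value at a torsion point $y\in F_\p/\O_\p$ is $\mathbf e(ty)$, where $\mathbf e$ is the trace followed by a fixed character of $\Q_p$. We define $\varpi$ by $w_\tau=-\varpi z_\tau$.

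Let $\Lambda=W_m[[V]]$, with maximal ideal $\m$, and put $P=H^n_\m(\Lambda)$. Taking residues against an invariant volume form identifies $P$ with $\cS(V)\otimes W_m$. An element $\alpha\in\O_\p^\times$ acts by $(\alpha\Phi)(t)=N(\alpha)\Phi(\alpha t)$. Choose a generator $t_0$ of $V$ and put $Y=t_0^{-1}\O_\p^\times$. We embed $\cS(Y)\otimes W_m$ equivariantly in $P$ by sending $\phi$ to the function
\begin{equation}\label{embed}
t\mapsto N(t/t_0)^{-1}\phi(t^{-1})\quad\text{on }t_0\O_\p^\times,
\end{equation}
extended by zero.

\begin{definition}(The local cocycle.)
Let $\Eu\in\Ext^n_{\O_\p^\times}(P,W_m)$ be the composite $P[-n]=R\Gamma_\m(\Lambda)\to\Lambda\to W_m$, where the last map is evaluation at the origin.
\end{definition}

Put $G_k=1+p^k\O_\p$, and let $\lambda_1,\dots,\lambda_n$ be a basis of the continuous homomorphisms $G_2\to\Z_p$.

\begin{lemma}\label{local}
There is a nonzero $\kappa\in\Z_p$, independent of $m$, such that the restriction of $\Eu(1_Y)$ to $G_2$ is $\kappa\,\lambda_1\cup\dots\cup\lambda_n$.
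\end{lemma}

\begin{proof}
The construction is defined over $\Z/p^m$. The discrete and continuous cohomology of $\Z_p^n$ agree for finite coefficients, so a constant $\kappa\in\Z_p$ exists. All cosets of $G_2$ in $Y$ contribute equally, because $\O_\p^\times$ is abelian. Let $f_k$ be the indicator function of $t_0^{-1}G_k$. Then $\Eu(f_2)$ is the corestriction of $\Eu(f_k)\in H^n(G_k,\Z/p^m)$, and corestriction is bijective in top degree. It therefore suffices to show that $\Eu(f_k)\ne0$ for $m=1$ and $k$ large.

As a module over $\F_p[[p^kV]]$, the ring $\F_p[[V]]$ is the direct sum of the spaces of measures on the cosets of $p^kV$. The element $f_k$ generates the socle of $H^n_\m(M)$, where $M$ is the summand for the coset $-t_0(1+p^k\O_\p)$. Parametrize this coset by $x\in\O_\p$. Then $M=\F_p[[\O_\p]]$, and $1+p^kb$ acts by
\begin{equation}\label{affine}
x\mapsto b+(1+p^kb)x.
\end{equation}
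So $\Eu(f_k)$ is, up to a unit, the pullback of a class $\epsilon\in H^n(\mathrm{Aff},\F_p)$ that does not depend on $k$, where $\mathrm{Aff}=\O_\p\rtimes G_1$. By construction, $\epsilon$ is the image of a class in $H^n(\mathrm{Aff},M)$.

The Koszul complex shows that $H^i(\O_\p,M)=0$ for $i<n$, and that
\[
H^0(\O_\p,H^n_\m(M))\to H^n(\O_\p,M)\to H^n(\O_\p,\F_p)
\]
are isomorphisms. Hence $\epsilon$ is nonzero on the subgroup of translations. Moreover $H^n(\mathrm{Aff},M)=H^n(\O_\p,M)^{G_1}$ both in discrete and in continuous cohomology. So $\epsilon$ is continuous, and is inflated from a finite quotient of $\mathrm{Aff}$. Let $b$ run through a $\Z_p$-basis of $\O_\p$. For large $k$, the maps \eqref{affine} have the same images in that quotient as the translations by $b$. Therefore $\Eu(f_k)\neq0$.
\end{proof}

\subsection{The Eisenstein cocycle}

Fix a prime $\cc\nmid p$ of $F$, of absolute norm $\mathrm N\cc$. Let $\Gamma\subset F^\times$ be the group of elements that are units at all primes dividing $\p\cc$. Let $\A$ be the restricted product of the $F_v$ over the finite primes $v\nmid\p\cc$, with maximal compact subring $\widehat\O$.

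Every $\alpha\in\Gamma\cap\O_F$ is an \'etale isogeny of $A$. Let $\widetilde A$ be the inverse limit of $A_{W_m}$ under these isogenies. The group $\Gamma$ acts on $\widetilde A$. A generator of a power of $\pb$ acts nilpotently on $H^j(A_{W_m},\O)$ for $j>0$, so
\begin{equation}\label{acyclic}
R\Gamma(\widetilde A,\O)=W_m.
\end{equation}
The fibre of $\widetilde A$ over the origin is $\widehat\O$, and its $\Gamma$-translates form a copy of $\A$. The group $A[\cc]$ lifts canonically to $\widetilde A$, and it meets $\A$ only in $0$.

Let $I$ be the complex of global sections of the Godement resolution of $\O_{\widetilde A}$. For an open set $Z\subset\A$, let $I_Z$ be the subcomplex of sections supported in some compact open subset of $Z$. Passing to the limit over the finite levels gives $I_Z\simeq\cS(Z)\otimes P[-n]$. Consider the $\Gamma$-equivariant map of complexes
\[
\ell=\sum_{y\in A[\cc]}\ev_y-\mathrm N\cc\cdot\ev_0:\ I\to W_m.
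\]
It kills the constants $W_m\subset I$ and the subcomplex $I_{\A\setminus0}$, so both embed in the mapping fibre $\fib(\ell)$. By \eqref{acyclic}, the natural map $W_m[-1]\to\fib(\ell)/W_m$ is a quasi-isomorphism. In the derived category of $\Gamma$-modules we thus have a retraction
\begin{equation}\label{retraction}
\fib(\ell)\to W_m[-1].
\end{equation}

\begin{definition}(The Eisenstein cocycle.)
Let
\[
\Psi\in\Ext^{n-1}_\Gamma\big(\cS(\A\setminus0)\otimes P,\,W_m\big)
\]
be the restriction of \eqref{retraction} to $I_{\A\setminus0}$. These classes are compatible as $m$ varies.
\end{definition}

\begin{lemma}\label{boundary}
Let $\partial$ be the connecting map of the sequence
\[
0\to\cS(\A\setminus0)\otimes P\to\cS(\A)\otimes P\to P\to0.
\]
Then $\langle\Psi,\partial x\rangle=\pm(\mathrm N\cc-1)\langle\Eu,x\rangle$ for all $x\in H_n(\Gamma,P)$.
\end{lemma}

\begin{proof}
On $I_\A$ we have $\ell=(1-\mathrm N\cc)\ev_0$. The map $\ev_0$ factors through $I_\A/I_{\A\setminus0}\simeq P[-n]$. Pulling back along $\mathrm{Spec}\,\Lambda\to\widetilde A$ identifies it with $\Eu$. Hence the exact sequence
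\[
0\to I_{\A\setminus0}\oplus W_m[-1]\to\fib(\ell|I_\A)\to I_\A/I_{\A\setminus0}\to0
\]
has connecting map $(\partial,\pm(\mathrm N\cc-1)\Eu)$. The map $(\Psi,\mathrm{id})$ on the first term extends to the middle term by \eqref{retraction}. Its composite with the connecting map is therefore zero.
\end{proof}

\subsection{Complex values}

Let $\phi$ be a locally constant, compactly supported function on $(\A\setminus0)\times F_\p/\O_\p$ with algebraic values. For $l\ge3$ put
\[
\phi^{(l)}(x,t)=N(t)^{l-1}\sum_{y\in F_\p/\O_\p}\phi(x,y)\,\mathbf e(ty),\qquad t\in V.
\]
A multiple of $\phi^{(l)}$ has values in $W$, so it can be paired with $\Psi$ for every $m$, and we pass to the limit. Put $\phi_\cc=1_{\cc^{-1}\O_\cc}-\mathrm N\cc\cdot1_{\O_\cc}$.

\begin{proposition}\label{values}
Let $U'\subset\O_F^\times$ be a torsion-free subgroup of finite index that fixes $\phi$ and on which $N=1$. Let $[U']\in H_{n-1}(U',\Z)$ be its fundamental class, for a fixed orientation. Then
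\[
\big\langle\Psi,[U']\otimes\phi^{(l)}\big\rangle=C\big((l-1)!\,\varpi^l\big)^n\sum_{a\in F^\times/U'}\frac{\phi(a)\phi_\cc(a)}{N(a)^l},
\]
where $C\neq0$ depends only on $F$.
\end{proposition}

\begin{proof}
After acting by $\Gamma$, we may assume that $\phi$ is $\widehat\O$-periodic. It is then a function on a finite set $Z$ of torsion sections of $A_W$, disjoint from $A[\cc]$. Shrink $U'$ so that it fixes $Z$ and $A[\cc]$ pointwise.

Integrating $\mathbf e(ty)N(t)^{l-1}$ against a measure amounts to applying $\prod_\tau(\partial/\partial z_\tau)^{l-1}$ to the corresponding function and evaluating at $y$. So a multiple of $\phi^{(l)}$ is the reduction of a $U'$-invariant class $f\in H^n_Z(A_W,\O)$. Up to this multiple and a fixed constant, $f$ is given at $a\in Z$ on the generic fibre by $\phi(a)(l-1)!^n/\prod z_\tau^l$, in coordinates centred at $a$.

The class $f$ defines an element of $H^n(U',\fib(\ell))$, where $\fib(\ell)$ is now formed on $A_W$. We shall show that over $\C$ this element comes from an explicit class in $H^{n-1}(U',\C)$. By flat base change, a nonzero multiple of it then comes from $H^{n-1}(U',W)$. Since \eqref{retraction} is a retraction, such a class is unique and its value on $[U']$ is the pairing we want.

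We compute with Dolbeault currents that are smooth outside $Z$. The group $U'$ acts freely and cocompactly on $\mathcal Y=\mathbb R_{>0}^{\Sigma_F}/\mathbb R_{>0}$ by $y_\tau\mapsto|\tau(u)|^{-2}y_\tau$. Number the elements of $\Sigma_F$ and put $d=\bar\partial+d_y$. Consider the Cauchy--Fantappi\`e form
\[
\omega=\sum_j(-1)^j\zeta_j\,d\zeta_1\wedge\dots\wedge\widehat{d\zeta_j}\wedge\dots\wedge d\zeta_n,\qquad \zeta_j=\frac{y_j\bar w_j}{\sum_iy_i|w_i|^2}.
\]
It is $U'$-invariant, and it is closed away from $w=0$ because $\sum w_j\zeta_j=1$. Its component of degree $0$ on $\mathcal Y$ is the Bochner--Martinelli kernel, and its other components are less singular. So $d\omega$ is a nonzero constant times the Dirac current at $w=0$. When all $w_j\ne0$, the numbers $w_j\zeta_j$ identify $\mathcal Y$ with the standard simplex, whence
\begin{equation}\label{cauchy}
\int_{\mathcal Y}\omega=\frac{\pm1}{(n-1)!\,w_1\cdots w_n}.
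\end{equation}

The form $\omega_l=\prod_j(-\partial/\partial w_j)^{l-1}\omega$ is $O(|w|^{-nl})$, locally uniformly in $y$, and $nl>2n$. Hence $g=\sum_a\phi(a)\,\omega_l(w-a)$ converges, where $a$ runs over the elements of $F$ that are integral at $\cc$. It is a $U'$-invariant current on $A(\C)\times\mathcal Y$, and a fixed multiple of $(-\varpi)^{nl}dg$ represents $f$. The class we are looking for is therefore the same multiple of $\pm(-\varpi)^{nl}\ell(g)$. Integrating over $\mathcal Y/U'$, unfolding, and differentiating \eqref{cauchy} gives the formula.
\end{proof}

\section{Values of $p$-adic $L$-functions}\label{sec3}

\subsection{The cycle $\vartheta$ and the $p$-adic $L$-function}\label{measure}

Choose a complement $U_0$ to the roots of unity in $\O_F^\times$. Let $\mathcal I$ be the group of fractional ideals prime to $\p\cc$. By Shapiro's lemma, $H_{n-1}(\Gamma,\Z[\mathcal I])$ is a sum of copies of $H_{n-1}(\O_F^\times,\Z)$ indexed by the ideal classes. Let $\vartheta$ be the class all of whose components are $[U_0]$. It is invariant under translation by $\mathcal I$.

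Let $S\ne\emptyset$ be a finite set of primes not dividing $\p\cc$, and put
\[
J=Y\times\A^\times\Big/\prod_{v\notin S}\O_v^\times.
\]
Sending an ideal to the indicator function of the set of its generators, we view $\vartheta$ as an element of $H_{n-1}(\Gamma,\cS(J))$. Define $j:\cS(J)\otimes W_m\to\cS(\A\setminus0)\otimes P$ by \eqref{embed} on $Y$, by extension by zero at $v\in S$, and by $1_{x\O_v^\times}\mapsto1_{x\O_v}$ at the other primes.

\begin{definition}
For a locally constant function $f:G_S\to W_m$, put $f^\vee(x)=f(\rec(x)^{-1})$, which is a $\Gamma$-invariant function on $J$. Put
\[
\mu_S(f)=\langle\Psi,j(f^\vee\vartheta)\rangle.
\]
In the limit over $m$ this is a $W$-valued measure on $G_S$. For a character $\xi$ we set $L_S(\xi)=\mu_S(\xi)/(\xi(\cc)^{-1}-\mathrm N\cc)$.
\end{definition}

\begin{proposition}\label{interpolation}
The function $L_S$ satisfies \eqref{interp}, with $C_F$ independent of $S$ and $\cc$.
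\end{proposition}

\begin{proof}
Let $\psi_f$ be the character of the finite id\`eles attached to $\psi$, so that $\psi_f(a)=N(a)^{-l}$ for $a\in F^\times$ and $\hat\psi_\p=\psi_\p N^l$. Write $\psi_\p(t)1_{t_0\O_\p^\times}(t)=\sum_y\phi_\p(y)\mathbf e(ty)$. Put $\phi_v=\psi_v^{-1}1_{\O_v^\times}$ for $v\in S$, and $\phi_v=1_{\O_v}$ for the other $v\nmid\p\cc$, and let $\phi$ be the product of these functions. Then $j(\hat\psi^\vee\vartheta)$ is a fixed multiple of $\sum_x\psi_f(x)^{-1}[U_0]\otimes(x\phi)^{(l)}$, where $x\in\A^\times$ runs over representatives of the ideal classes.

Apply Proposition \ref{values} to a subgroup of $U_0$. The resulting sum unfolds to the zeta integral of $\phi\phi_\cc\psi_f$ over the finite id\`eles, which is a product of local integrals. These are $1$ at $v\in S$, the Euler factor at the good primes, and the Euler factor times $\psi(\cc)^{-1}-\mathrm N\cc$ at $\cc$. At $v\mid\p$, Tate's local functional equation gives a constant times $\gamma(1,\psi_v^{-1})$, formed with the additive character $\mathbf e^{-1}$.
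\end{proof}

A measure is determined by its values on the twists of one $\hat\psi$ by the characters of finite order. So $L_S$ is independent of $\cc$, and for a character $\xi$ of $G_S$ and a prime $v\notin S$ with $v\nmid\p$ we have
\begin{equation}\label{euler}
L_{S\cup\{v\}}(\xi)=(1-\xi(v))L_S(\xi).
\end{equation}
We use \eqref{euler} to define $L_\emptyset(\xi)$ for $\xi\ne1$.

\begin{proposition}\label{artin}
Let $\theta_i$ be characters of finite order of finite extensions $F_i/F$, with $\sum n_i\Ind_{F_i}^F\theta_i=0$. Let $T\neq\emptyset$ be a finite set of primes of $F$ not dividing $\p$. Let $S_i$ consist of the primes of $F_i$ above $T$ and the primes not dividing $\p$ at which $\theta_i$ ramifies. Then $\prod_iL_{S_i}(\theta_i\cdot\xi|_{F_i})^{n_i}$, as a function of the character $\xi$ of $G_T$, is a nonzero constant independent of $T$. After clearing denominators, this is an identity of measures on $G_T$.
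\end{proposition}

\begin{proof}
Fix an everywhere unramified $\psi$ as in \eqref{interp}, which exists when $|\O_K^\times|$ divides $l$. It suffices to check the identity when $\xi$ is a twist of $\hat\psi$ of finite order. The complex $L$-values cancel. The factors $\gamma$ are additive, and they are inductive up to constants that do not depend on the character \cite[\S4]{De}.
\end{proof}

\subsection{Leading terms}

Extend $U_0$ to a complement $\Delta$ of the roots of unity in $\O_{F,S}^\times$. Put $\Delta_1=\Delta\cap G_2$, and let $h_S$ be the class number of $\O_{F,S}$.

\begin{proposition}\label{leading}
Let $\chi$ be a character of finite order of $G_S$, and let $R\subsetneq S$ be a set of $r$ primes at which $\chi$ is locally trivial. Let $\eta:G_S\to\Z/p^m$ be $r!$ times a continuous homomorphism, so that $e^{s\eta}$ is defined modulo $s^{r+1}$. Then
\[
\mu_S(\chi e^{s\eta})\equiv B\big((\eta_v)_{v\in R}\big)\,s^r\pmod{s^{r+1}},
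\]
where $B$ is multilinear. If $\chi=1$ and $S=R\cup\{v_0\}$, and if $\delta_1,\dots,\delta_{n+r}$ is a basis of $\Delta_1$, then
\begin{equation}\label{classnumber}
[\Delta:\Delta_1]\,B=\pm(\mathrm N\cc-1)\,h_S\,\kappa\,\det\begin{pmatrix}\lambda_i(\delta_k)\\ \eta_v(\delta_k)\end{pmatrix}.
\end{equation}
\end{proposition}

\begin{proof}
Let $o_v\in H^1(F_v^\times,\cS(F_v^\times))$ be the class of $a\mapsto(a-1)1_{\O_v}$. It is the image of $1$ under the connecting map of
\begin{equation}\label{localseq}
0\to\cS(F_v^\times)\to\cS(F_v)\to\Z\to0.
\end{equation}
The product of the $o_v$ comes from a generator of $H^{|S|}(\Z^S,\Z[\Z^S])$. Poincar\'e duality for $\Delta$ therefore gives
\[
\vartheta=\pm\sum_{\mathfrak a}\Big([\Delta]\cap\bigcup_{v\in S}o_v\Big)\otimes1_Y\otimes[\mathfrak a],
\]
where $\mathfrak a$ runs over the ideal classes of $\O_{F,S}$.

Write $(\chi e^{s\eta})^\vee=\prod_vf_v$, a product of local characters. Multiplication by $f_v$ is equivariant once the action of $F_v^\times$ on the target is twisted by $f_v$, and the product of all these twists is trivial on $\Delta$. For $v\in R$ we have $f_v=e^{-s\eta_v}$. The cocycle $f_vo_v$ is the twisted coboundary of $f_v1_{\O_v}$, computed among all functions on $F_v^\times$. Since $1_{\O_v}\in\cS(F_v)$, this cocycle is cohomologous, with values in $\cS(F_v)$, to the twisted coboundary of $(f_v-1)1_{\O_v}$. The latter is congruent to $-s\,c_v$ modulo $s^2$, where
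\[
c_v(a)=(a-1)(\eta_v1_{\O_v})\in\cS(F_v)\otimes W_m.
\]
The cup product over $R$ is thus $(-s)^r\bigcup c_v$, and all other factors may be reduced modulo $s$. As $S\ne R$, the resulting cycle is still supported in $\A\setminus0$. This proves the first assertion.

In the second case the cycle is $\pm\sum_{\mathfrak a}([\Delta]\cap(o_{v_0}\cup\bigcup_Rc_v))\otimes1_Y\otimes1_{\mathfrak a}$. It is the boundary, for \eqref{localseq} at $v_0$, of the $n$-cycle obtained by omitting $o_{v_0}$. That sequence maps to the one in Lemma \ref{boundary}, the map on the quotients being evaluation at $0$. We have $c_v(a)(0)=-\eta_v(a)$ and $1_{\mathfrak a}(0)=1$. Hence
\[
B=\pm(\mathrm N\cc-1)\,h_S\Big\langle\Eu(1_Y)\cup\bigcup_{v\in R}\eta_v,\ [\Delta]\Big\rangle.
\]
Now restrict to $\Delta_1$ and apply Lemma \ref{local}.
\end{proof}

\subsection{Auxiliary primes}\label{aux}

Fix a nonprincipal ultrafilter on the positive integers, along which all limits in $m$ will be taken. Let $\K\supset\C_p$ be the field of bounded sequences in $\C_p$ modulo those tending to zero. For a sequence of $\Z_p$-modules $M_m$ with a bounded number of generators, put
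\[
(M_m)^\natural=\Q_p\otimes\varprojlim_k\ \big(\text{ultraproduct of the }M_m/p^k\big).
\]
This is a finite-dimensional vector space, and kernels and cokernels of bounded exponent do not affect it.

An \emph{auxiliary prime} of $F$ is a sequence $q=(q_m)$ of primes whose absolute norms tend to $1$ in $\Z_p$. Two sequences that agree along the ultrafilter are identified. Let $Q$ be a finite set of auxiliary primes, and let $T=(T_m)$ be the union of $Q$ and the primes above $\pb$. Define $\X(Q)$ to be the dual of $(G_{T_m}\widehat\otimes\Z_p)^\natural$. A multiple of any $\eta\in\X(Q)$ is represented by homomorphisms $\eta_m:G_{T_m}\to\Z/p^{k_m}$ with $k_m\to\infty$.

The space $\X(\emptyset)$ consists of the homomorphisms $\eta$ of the introduction. It contains the restrictions $\eta_\p$ and $\eta_{\pb}$ of the characters of the $\Z_p$-extensions of $K$ unramified outside $\p$ and $\pb$ respectively. For every ordinary prime $v\nmid\p$ we have $\eta_\p(v)\ne0$, because it is a nonzero multiple of the logarithm of an element of $K^\times$ that is a unit at $\p$ and has infinite order.

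We call $Q$ \emph{admissible} if, for each $q\in Q$, we have $\eta_\p(q)\neq0$ and some element of $\X(Q)$ is ramified at $q$. Admissibility passes to unions, and to the set of primes above $Q$ in a finite extension. It implies that
\begin{equation}\label{ranktwo}
\text{the map }\eta\mapsto\eta_v\text{ on }\X(Q)\text{ has rank at least two, for every }v\in T.
\end{equation}

\subsubsection*{The analytic polynomial}
Let $\theta$ be a character of finite order of $F$. Let $r(\theta)$ be the number of $v\in T$ at which $\theta$ is locally trivial, diminished by one if $\theta=1$. Let $S_m$ be the union of $T_m$ and the primes $v\nmid\p$ at which $\theta$ ramifies. Put
\[
\mathbf L(\theta,\eta;s)=\frac{1}{\theta(\cc)^{-1}e^{-s\eta(\cc)}-\mathrm N\cc}\ \sum_{j\ge0}\lim_m\mu_{S_m}(\theta\eta_m^j)\frac{s^j}{j!}\ \in\K[[s]].
\]
By Proposition \ref{leading},
\[
\mathbf L(\theta,\eta;s)=\Theta_\theta(\eta)\,s^{r(\theta)}+O(s^{r(\theta)+1}),
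\]
where $\Theta_\theta$ is a polynomial on $\X(Q)$ given by a multilinear form in local components $\eta_v$. If $\theta\ne1$ is locally trivial on all of $S_m$, we first adjoin a prime $v$ with $\theta(v)\neq1$ and use \eqref{euler}.

\subsubsection*{The regulator polynomial}
Let $L/F$ be a finite Galois extension with group $\G$, and let $T_L$ be the set of primes above $T$. Put $U_L=(\O_{L,T_m}^\times\otimes\Z_p)^\natural$. For $w$ above $v$, let $\eta_w$ be $\eta_v$ composed with the local norm. We have a $\G$-equivariant map
\[
A_\eta:U_L\otimes\C_p\to Y_L=\C_p^{\Sigma_L}\oplus\C_p^{T_L},\qquad u\mapsto\big((\log_p\tau u)_\tau,\,(-\eta_w(u))_w\big).
\]
On local units above $\p$, the sum $\sum_{w\mid\p}\eta_w$ is a linear form $\nu_\eta$ in the $\log_p\tau$. By the reciprocity law, the image of $A_\eta$ lies in the hyperplane $Y_\eta$ defined by $\sum_wy_w=\nu_\eta((y_\tau)_\tau)$. By Dirichlet's theorem, $U_L\otimes\C_p\simeq Y_\eta$ as $\G$-modules.

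Extend $A_\eta$ to $(U_L\otimes\C_p)\oplus\C_p$ by sending $1$ to $(0;1,\dots,1)$. For a character $\theta$ of $\G$, let $D_\theta(\eta)$ be the determinant of this map on the $\theta^{-1}$-eigenspaces, in fixed bases. Let $D_L(\eta)$ be its determinant on the whole space.

We write $\sim$ for equality up to a factor in $\K^\times$. Up to $\sim$, the polynomial $D_\theta$ does not depend on $L$. The two families have the following properties.

\begin{enumerate}
\item[(P1)] $\Theta_1\sim D_1$, over every field $F$. This is \eqref{classnumber}, since $h_S$ and $[\Delta:\Delta_1]$ are bounded independently of $m$.
\item[(P2)] If $\sum n_i\Ind_{F_i}^F\theta_i=0$, then $\prod\Theta_{\theta_i}^{n_i}\sim1$ and $\prod D_{\theta_i}^{n_i}\sim1$ on $\X(Q)$, after clearing denominators. The first relation follows from Proposition \ref{artin}, as $\sum n_ir(\theta_i)=0$. The second follows from Frobenius reciprocity.
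\item[(P3)] Suppose that a prime $q$ is added to $Q$. On the subspace $\X(Q)$, the new $\Theta_\theta$ and $D_\theta$ are, up to $\sim$, the old ones multiplied by $\eta(q)$ if $\theta(q)=1$, and the old ones otherwise. This follows from \eqref{euler} and from expanding the determinant along the new row.
\end{enumerate}

\subsection{The leading term formula}

\begin{lemma}\label{key}
For every finite extension $F/K$, every admissible $Q$ and every character $\theta$ of finite order of $F$, we have $\Theta_\theta\sim D_\theta$ on $\X(Q)$.
\end{lemma}

The proof is given in Section \ref{sec4}.

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Take $Q=\emptyset$. Then $\mathbf L(\chi,\eta;s)$ is the Taylor series of $L_p(\chi e^{s\eta})$, and $D_\chi\sim\Reg(\chi,\cdot)$. Lemma \ref{key} gives the second formula of the theorem. The constant can be taken in $\C_p^\times$, since both polynomials have coefficients in $\C_p$.

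Now take $\eta=\eta_\p$, which is unramified at $R$. By \eqref{euler}, the coefficient of $s^r$ is $L_p^*(\chi)\prod_{v\in R}(-\eta_\p(v))$. We also have $\Reg(\chi,\eta_\p)=\Reg(\chi)\prod_{v\in R}(-\eta_\p(v))$. The product is nonzero, so the first formula follows.

If $\Reg(\chi)\neq0$, then $\Reg(\chi,x\eta_\p+y\eta_{\pb})$ is a nonzero binary form of degree $r$. This gives the corollary.
\end{proof}

\section{Proof of Lemma \ref{key}}\label{sec4}

\subsection{Strategy of the proof}

For an abelian extension $H/F$, properties (P1) and (P2) give
\begin{equation}\label{product}
\prod_\theta\Theta_\theta\sim\prod_\theta D_\theta,
\end{equation}
where $\theta$ runs over the characters of $\Gal(H/F)$. We first add auxiliary primes until the right side is nonzero. This step replaces the conjectures of Leopoldt and Gross. We then add further primes to make the $D_\theta$ irreducible, and conclude that $\Theta_\theta\sim D_{\theta^a}$ for some exponent $a$. Next we show, by Brauer's theorem, that $a$ depends neither on $\theta$ nor on $F$. It can therefore be computed for $F=K$, where elliptic units show that $a=1$.

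\subsection{Choosing auxiliary primes}

Let $L/F$ be Galois. Let $B_L$ be the result of applying $\natural$ to the pro-$p$ parts of the groups $\prod_w\O_{L,w}^\times$, where $w$ runs over the primes above $p$ and $Q$. For $b\in B_L$ and $\eta\in\X(Q)$, put $\eta(b)=\sum_w\eta_w(b_w)$. Let $B_L^1$ be the kernel of the cyclotomic character. The inertia groups generate a subgroup of bounded index in $G_{T_m}$. So, as $b$ runs over $B_L^1$, the linear form $\eta\mapsto\eta(b)$ runs over all forms on $\X(Q)$ that kill the cyclotomic character.

\begin{lemma}\label{cheb}
Let $c:U_L\to\Q_p$ be linear and let $b\in B^1_L$. There are an auxiliary prime $q\notin Q$ of $F$ that splits completely in $L$, and a prime $\q$ of $L$ above it, with the following properties.
\begin{enumerate}
\item There is an isomorphism $t_\q:((\O_L/\q_m)^\times\otimes\Z_p)^\natural\to\Q_p$ that induces $c$ on $U_L$.
\item There is an element $\beta$ of the new unit space whose valuation is nonzero at $\q$ and zero elsewhere, and whose image in $B_L$ is $b$. In particular $-\eta_\q(\beta)=\eta(b)$ for $\eta\in\X(Q)$.
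\end{enumerate}
\end{lemma}

\begin{proof}
We may multiply $c$ and $b$ by powers of $p$. Represent them modulo $p^k$, where $k=k_m\to\infty$. Let $L'$ be the ray class field of $L$ modulo $p^kQ_m$. The Artin symbol of $b$ in $\Gal(L'/L)$ may be taken to be trivial on $\mu_{p^k}$. Let $L''$ be obtained from $L'$ by adjoining the $p^k$-th roots of the $T_m$-units of $L$.

By Schinzel's theorem \cite[Theorem 2]{Sc}, if the $p^k$-th roots of $u$ generate an abelian extension of $L$, then $u^{|\mu(L)|}$ is a $p^k$-th power in $L$. So the Kummer map $\Gal(L''/L')\to\Hom(\O_{L,T_m}^\times,\mu_{p^k})$ has cokernel of bounded exponent. After multiplying $c$ and $b$ by a fixed power of $p$, we can therefore find $\sigma\in\Gal(L''/L(\mu_{p^k}))$ with Kummer character $c$ whose restriction to $L'$ is the class of the principal ideals with a generator congruent to $b$. Chebotarev's theorem gives a prime $\q_m$ of degree one with Frobenius $\sigma$, and we let $\beta_m$ be such a generator of $\q_m$. The last assertion is the reciprocity law.
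\end{proof}

We shall also use the following consequence of class field theory and of the boundedness of the class number of $\O_{F,T_m}$.

\begin{enumerate}
\item[(P4)] Suppose that one or several primes are added by Lemma \ref{cheb}, and that the sum of their forms $c$ vanishes on $U_F$. Then there is a character $\eta'$ that equals $t_\q$ on the local units at each new prime, is unramified above $\p$, and is locally trivial at every $v\in T$.
\end{enumerate}

The \emph{column} of $b$ is the vector $((\log_p\tau b)_\tau,(-\eta_w(b_w))_w)\in Y_L$. The columns of $B_L$ span the coordinates indexed by $\Sigma_L$ and by the primes at which $\eta$ is ramified. The valuations at the primes of $T_L$ are independent linear forms on $U_L$. Hence:

\begin{enumerate}
\item[(P5)] If $\eta_v\ne0$ for all $v\in T$, then the image of $A_\eta$ and the columns of $B_L$ span $Y_L$. The same holds for points $\eta$ of $\X(Q)$ with coordinates in any extension field.
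\end{enumerate}

\subsection{Non-vanishing of \eqref{product}}

\begin{lemma}\label{nonzero}
Let $L/F$ be Galois and let $Q$ be admissible. There is an admissible $Q'\supset Q$ such that $\dim\X(Q')\ge3$ and $D_L\neq0$ on $\X(Q')$.
\end{lemma}

\begin{proof}
Let $\eta\in\X(Q)$ be unramified above $\pb$, with $\eta_v\neq0$ for all $v\in T$. The character $\eta_\p$ is an example. Suppose that $Z=\ker A_\eta$ is nonzero. We shall add two primes and find a character of the same kind with a smaller kernel.

The $\G$-module $Z'=Y_\eta/\mathrm{im}\,A_\eta$ is isomorphic to $Z$. The components of $b$ above $\pb$ do not affect its column, so (P5) holds with $B^1_L$ in place of $B_L$. It follows that $Z'$ is spanned by the columns of the $b\in B_L^1$ with $\eta(b)=0$. We can therefore choose such a $b$, and a form $c$, for which
\begin{equation}\label{perturb}
u\mapsto\sum_{\sigma\in\G}c(\sigma^{-1}u)\cdot(\text{column of }\sigma b)
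\end{equation}
induces a nonzero map $Z\to Z'$. Choose $b_0\in B_L^1$ such that $\eta(b_0)$, $\eta_\p(b_0)$ and $\eta_\p(b_0+b)$ are nonzero.

Add two primes, with data $(c,b_0+b)$ and $(-c,b_0)$, and let $\eta'$ be given by (P4). The new set is admissible. Consider the matrix of $A_{\eta+x\eta'}$. Its old rows do not depend on $x$. The block formed by the new rows and the conjugates of the two elements $\beta$ is $\eta(b_0)\cdot1+O(x)$. Eliminating this block leaves
\[
A_\eta+x\,\eta(b_0)^{-1}\cdot\eqref{perturb}+O(x^2),
\]
which has larger rank than $A_\eta$ for small $x\neq0$.

After finitely many steps the kernel is zero, and then $D_L\ne0$. Adding one more pair of primes increases the dimension of $\X(Q)$, and it preserves the non-vanishing by (P3).
\end{proof}

\subsection{Factoring \eqref{product}}

We say that $Q$ \emph{separates} an abelian extension $H/F$ if $D_H\ne0$ on $\X(Q)$ and the $D_\theta$, for the nontrivial characters $\theta$ of $\Gal(H/F)$, are multiplicatively independent modulo constants.

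\begin{proposition}\label{factor}
Let $H/F$ be abelian. Every admissible set is contained in an admissible set $Q'$ that separates $H/F$ and for which $\Theta_\theta\sim D_{\pi(\theta)}$ on $\X(Q')$, where $\pi$ is a permutation of the characters of $\Gal(H/F)$.
\end{proposition}

\begin{proof}
By Lemma \ref{nonzero} we may start from a set $Q$ such that $\X=\X(Q)$ has dimension at least three and all $D_\theta$ are nonzero. For $\theta\neq1$, let $A^\theta(\eta)$ be the square matrix whose determinant is $D_\theta$. Let $k\geq2$ be at least the size of each of these matrices.

Add primes $q_1,\dots,q_k$ in turn, with data $(c_i,b_i)$, where $c_i$ is a form on $U_H$ that vanishes on $U_F$, and $b_i\in B_H^1$. When adding $q_i$, extend $c_i$ by zero on the conjugates of $\beta_1,\dots,\beta_{i-1}$, and extend $b_i$ by zero above $q_1,\dots,q_{i-1}$. Then (P4) gives a character $\eta_i$ that is ramified at $q_i$ and locally trivial on $T$ and at $q_j$ for $j<i$. It is also trivial at $q_j$ for $j>i$, because $\eta_i(b_j)=0$. So, with $Q'=Q\cup\{q_1,\dots,q_k\}$, the space $\X(Q')$ consists of the characters $\eta+\sum x_i\eta_i$ with $\eta\in\X$.

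Put $\ell_i(\eta)=\eta(b_i)$, and mark the polynomials for $Q'$ with a prime. For $\theta\ne1$,
\begin{equation}\label{bordered}
D'_\theta=\det\begin{pmatrix}A^\theta&(b_j^\theta)_j\\(-x_ic_i^\theta)_i&\diag(\ell_i+\delta_i^\theta x_i)\end{pmatrix}
=D_\theta\det\big(\diag(\ell_i)+\diag(x_i)M^\theta\big).
\end{equation}
Here $c_i^\theta$ and $b_j^\theta$ are the $\theta^{-1}$-components of $c_i$ and of the column of $b_j$, and $M_{ij}^\theta=c_i^\theta(A^\theta)^{-1}b_j^\theta$ for $i\neq j$. We have no control over the constants $\delta_i^\theta$.

We choose the data so that the following conditions hold.
\begin{enumerate}
\item[(a)] $\ell_i(\eta_\p)\ne0$, and $\ell_i$ divides no $D_\theta$.
\item[(b)] For $i\neq j$, the products $M_{ij}^\theta M_{ji}^\theta$ ($\theta\neq1$) are nonzero and pairwise distinct.
\item[(c)] Let $\theta\ne1$, and let $e$ be the corank of $A^\theta$ at the generic point of a component of $D_\theta=0$. At that point, $b_1^\theta,\dots,b_e^\theta$ span the cokernel, and $c_1^\theta,\dots,c_e^\theta$ are independent on the kernel.
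\end{enumerate}
These are finitely many Zariski open conditions on a $\Q_p$-vector space, so it is enough to see that each is nonempty. For (a) this holds because $\dim\X\ge3$. For (b) it holds because the components of the data for different $\theta$ vary independently. For (c) it follows from (P5), since by \eqref{ranktwo} no $\eta_v$ vanishes on a hypersurface. By (a), the set $Q'$ is admissible.

Now regard the $D'_\theta$ as polynomials in $x_1,\dots,x_k$ over the function field $\K(\X)$. They have degree at most one in each variable. Normalize the constant term to be $1$, and let $a_i$ and $a_{ij}$ be the coefficients of $x_i$ and $x_ix_j$. Then
\[
a_ia_j-a_{ij}=M^\theta_{ij}M^\theta_{ji}/\ell_i\ell_j.
\]
A factorization would partition the variables, and the left side would vanish for $i$ and $j$ in different parts. So, by (b), the $D'_\theta$ are irreducible, pairwise nonassociate, and involve every variable. In particular $Q'$ separates $H/F$.

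Cancel $\Theta'_1\sim D'_1\ne0$ from \eqref{product}. Each $\Theta'_\theta$ has degree at most one in $x_1$, because it is multilinear in the local components and $x_1$ affects only the component at $q_1$. Unique factorization gives a permutation $\pi$ of the nontrivial characters, and $f_\theta\in\K(\X)^\times$, such that
\[
\Theta'_\theta=f_\theta D'_{\pi(\theta)},\qquad\prod_{\theta\ne1}f_\theta\in\K^\times.
\]
Setting all $x_i=0$ shows that $f_\theta\sim\Theta_\theta/D_{\pi(\theta)}$. So $f_\theta$ can have a pole only along a component of $D_{\pi(\theta)}=0$. By (a) and (c), the coefficient of $x_1\cdots x_e$ in $D'_{\pi(\theta)}$ does not vanish on that component, whatever the constants $\delta_i$ are. Since $\Theta'_\theta$ is a polynomial, there is no pole. The $f_\theta$ are thus polynomials with constant product, and so they are constants. Finally put $\pi(1)=1$.
\end{proof}

\subsection{Invariance of the permutation}

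\begin{lemma}\label{power}
For each $g\ge1$ and each $F$ there is a unique $a_F\in(\Z/g)^\times$ such that $\Theta_\theta\sim D_{\theta^{a_F}}$ on $\X(Q)$ for all admissible $Q$ and all characters $\theta$ of $F$ with $\theta^g=1$. If $L/F$ is Galois of degree dividing $g$, then $a_L=a_F$.
\end{lemma}

\begin{proof}
In Proposition \ref{factor}, apply \eqref{product} to the subfields of $H$. Since $Q'$ separates $H/F$, the permutation $\pi$ preserves every subgroup. So $\theta$ and $\pi(\theta)$ have the same kernel. By (P3), the relation $\Theta_\theta\sim D_{\pi(\theta)}$ then descends to every admissible subset of $Q'$, because the forms $\eta\mapsto\eta(q)$ are nonzero.

Given two choices of $(H,Q')$, apply the proposition to the compositum and the union, and descend. This shows that $\pi(\theta)$ depends only on $\theta$. We obtain a permutation $\pi_F$ of all characters of finite order of $F$, valid for all admissible sets.

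Let $F'/F$ be abelian, and let $\theta$ be nontrivial on $F'$. Choose $Q$ separating an abelian extension that contains $F'$ and the field cut out by $\theta$. By (P2), the polynomials $\Theta$ and $D$ of a character of $F'$ are, on $\X(Q)$, the products of those of its extensions to $F$. Hence
\begin{equation}\label{restriction}
\pi_{F'}(\theta|_{F'})=\pi_F(\theta)|_{F'}.
\end{equation}
This also holds if $\theta$ is trivial on $F'$.

Write $\pi_F(\theta)=\theta^{a(\theta)}$. Suppose that $\theta^g=1$, and let $\theta'$ have order $g$ with $\langle\theta\rangle\cap\langle\theta'\rangle=1$. Apply \eqref{restriction} to $\theta\theta'$ and to the fields cut out by $\theta$ and by $\theta'$. This gives $a(\theta\theta')\equiv a(\theta')$ modulo $g$, and $a(\theta\theta')\equiv a(\theta)$ modulo the order of $\theta$. One character $\theta'$ serves for any finite set of $\theta$, so a single exponent $a_F$ works for all of them. It is unique because separating sets exist. By \eqref{restriction}, it is unchanged in abelian extensions, and hence in solvable ones.

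For a general $L/F$, Brauer's theorem gives $1=\sum n_i\Ind_{F_i}^F\theta_i$, where the $\theta_i$ are characters of nilpotent groups $\Gal(L/F_i)$. Thus $a_{F_i}=a_L$ for all $i$, and we call this exponent $a$. The same relation holds with $\theta_i^a$ in place of $\theta_i$.

Let $\theta$ be a character of $F$ of order $g$, cutting out $H$. Choose an admissible $Q$ that separates $H/F$ and for which $D_{LH}\neq0$ on $\X(Q)$. None of the polynomials below is then zero on $\X(Q)$, and (P2) gives
\[
\Theta_\theta\sim\prod_i\Theta_{\theta_i\theta}^{n_i}\sim\prod_iD_{\theta_i^a\theta^a}^{n_i}\sim D_{\theta^a}.
\]
Therefore $a_F=a$.
\end{proof}

\subsection{The case $F=K$}

We use Katz's $p$-adic Kronecker limit formula, in the following form \cite[II.4.14 and II.5.2]{dS}. Let $S$ be a set of at least two primes of $K$, not containing $\p$ or $\cc$, where $\cc\nmid6$. Let $E'/K$ be a finite abelian extension unramified outside $S$. There is an elliptic unit $\varepsilon\in E'$ such that, for all characters $\xi$ of $\Gal(E'/K)$,
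\begin{equation}\label{kronecker}
\mu_S(\xi)=C\Big(1-\frac{\xi(\p)^{-1}}p\Big)\sum_{\sigma\in\Gal(E'/K)}\xi(\sigma)\log_p(\sigma\varepsilon).
\end{equation}
Here $C\neq0$ is independent of $S$, $E'$ and $\xi$.

\begin{lemma}\label{anchor}
We have $a_K=1$ for every $g$.
\end{lemma}

\begin{proof}
We may assume that $g>1$. Let $\chi$ be a character of $K$ of order $g$, unramified at $p$, with $\chi(\pb)\ne1$, and let $H$ be the field it cuts out. For each generator $\theta$ of $\langle\chi\rangle$, the $\theta^{-1}$-part of $\O_H[1/\pb]^\times\otimes\C_p$ is spanned by a unit. Its logarithm is nonzero by Brumer's theorem \cite{Br}.

Starting from $Q=\emptyset$, add two primes $q_1,q_2$ as in Proposition \ref{factor}, with one change. The values of $c_2$ on the conjugates of $\beta_1$, and the components of $b_2$ above $q_1$, are now required to vanish only in their $\Gal(H/K)$-invariant part. Let $\X^0\subset\X(\{q_1,q_2\})$ be the space of characters $\eta=x_0\eta_{\pb}+x_1\eta_1+x_2\eta_2$, all of which are unramified at $\p$.

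The $\chi^{-1}$-part $U^\chi$ of the new unit space has dimension three. On $\X^0$, the polynomial $D_\chi$ is the determinant formed from the row of logarithms and the two rows
\begin{equation}\label{tworows}
\begin{pmatrix}e_1x_1&a_1x_0+\delta_1x_1&m_{12}x_1\\e_2x_2&m_{21}x_2&a_2x_0+\delta_2x_2\end{pmatrix}.
\end{equation}
All the constants except $\delta_1$ and $\delta_2$ are at our disposal, and $\delta_1$ is known when $q_2$ is chosen. We arrange that the set is admissible, that $a_1a_2e_1e_2\ne0$, and that $e_2\delta_1\neq e_1m_{21}$. Then the two maximal minors of \eqref{tworows} that contain the first column are coprime. As in condition (b) above, we also arrange that the $D_\theta$, for the generators $\theta$ of $\langle\chi\rangle$, are nonzero and pairwise nonproportional on $\X^0$. It now suffices to show that $\Theta_\chi$ is a scalar multiple of $D_\chi$ on $\X^0$.

This is done with Kolyvagin's derivative classes. Let $E_m$ be the compositum of $H$ and the fields cut out by representatives of $\eta_{\pb},\eta_1,\eta_2$ modulo $p^{k}$, where $k=k_m$. Let $\varepsilon_m\in E_m$ be the unit in \eqref{kronecker}. In what follows we freely multiply by fixed powers of $p$, and replace $k_m$ by smaller sequences that still tend to infinity. Put
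\[
z(s)=\sum_{j\le3}z_j(\eta)s^j=\sum_\sigma\chi(\sigma)e^{s\eta(\sigma)}\otimes\sigma\varepsilon_m\ \in\ \Z_p[\chi][s]/(s^4)\otimes E_m^\times/p^k.
\]
Then $\sigma z(s)=\chi(\sigma)^{-1}e^{-s\eta(\sigma)}z(s)$. Since $E_m/K$ is unramified at $\p$, the field $E_m$ contains at most two roots of unity of $p$-power order. So Kummer classes descend from $E_m$ to $H$ up to bounded error.

Let $j\le2$, and suppose that $z_i=0$ for all $i<j$ and all $\eta$. Then $z_j+sz_{j+1}$ descends to a class in $H^1(H,\mu_{p^k}\otimes M)$, where $M=\Z_p[\chi][s]/(s^2)$ with Galois action $e^{s\eta}$. Its reduction modulo $s$ has trivial valuation outside $\pb$, $q_1$ and $q_2$. In the limit it defines $\varkappa_j(\eta)\in U^\chi$, a homogeneous polynomial of degree $j$ in $\eta$. Because this class lifts modulo $s^2$, its cup product with $\eta$ vanishes. Taking local invariants at $\q_1$ and $\q_2$ shows that $\varkappa_j(\eta)$ lies in the kernel of \eqref{tworows}.

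The maximal minors of \eqref{tworows} are coprime and of degree two. Hence $\varkappa_0=0$, then $\varkappa_1=0$, and $\varkappa_2$ is a scalar multiple of the vector of cofactors. By \eqref{kronecker}, $\Theta_\chi\sim\log_p\varkappa_2$ on $\X^0$. The logarithm of the vector of cofactors is $D_\chi$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Let $L$ be a finite Galois extension of $K$ containing $F$, and let $g$ be a multiple of $[L:K]$ and of the order of $\theta$. By Lemmas \ref{power} and \ref{anchor}, $a_F=a_L=a_K=1$.
\end{proof}

\end{document}
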